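# Deformation invariance of the Gopakumar–Vafa invariants of Maulik and Toda

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maulik and Toda defined Gopakumar–Vafa invariants of Calabi–Yau threefolds using vanishing cycles, conditionally on a conjecture about orientations, and left their deformation invariance open. We prove the orientation conjecture. We then prove that the invariants are constant in every smooth projective family, in every genus and curve class. The mechanism is an index formula on the Chow variety, proved by the cosheaf method of Maulik and Treumann.

## 1. Introduction

Let $X$ be a smooth projective complex threefold with trivial canonical bundle, and let $\beta\in H_2(X,\mathbb Z)$. Let $M_\beta(X)$ be the moduli scheme of stable one-dimensional sheaves $E$ with $[E]=\beta$ and $\chi(E)=1$. Let $\pi:M_\beta(X)^{\rm red}\to {\rm Chow}_\beta(X)$ be the Hilbert–Chow map.

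The scheme $M_\beta(X)$ has a canonical d-critical structure [Jo, BBBJ], with virtual canonical bundle $K^{\rm vir}=\det R{\rm Hom}(E,E)$. A square root of $K^{\rm vir}$, called an orientation, determines a perverse sheaf $\varphi$ of vanishing cycles [BBDJS, KL].

Maulik and Toda [MT] conjectured that $K^{\rm vir}$ is trivial locally over the Chow variety. Granting this, choose a trivial square root over a neighbourhood of a cycle $\gamma$ and put
$$\nu^i(\gamma)=\chi\big({}^p\mathcal H^i(R\pi_*\varphi)_\gamma\big).$$
This is independent of the choice [MT, Lemma A.5]. The Gopakumar–Vafa invariants are defined by
$$\sum_i\Big(\int_{{\rm Chow}_\beta(X)}\nu^i\,d\chi\Big)y^i=\sum_{g\ge0}n_{g,\beta}(X)\,(y^{1/2}+y^{-1/2})^{2g}.$$

They are conjectured to determine the Gromov–Witten invariants, so they ought to be deformation invariant. Maulik and Toda showed that the earlier definitions of Hosono–Saito–Takahashi and Kiem–Li fail this test. Of their own definition they wrote that they "do not see a mechanism for this in general families".

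### Previous results

To my knowledge, the state of the art was as follows.

- In genus $0$, invariance follows from Behrend's theorem [Be], which identifies $n_{0,\beta}$ with Katz's virtual count [Ka].
- In higher genus it was known only in special geometries. Examples are certain classes on Enriques Calabi–Yau threefolds [MT] and families of Hitchin systems (de Cataldo–Maulik [dCM]).
- Agreement with stable pair invariants was known in special cases. These include smooth curves and irreducible cycles on local surfaces [MT], and all classes on local $\mathbb P^2$ and local $\mathbb P^1\times\mathbb P^1$ (Zhao [Zh]).
- The orientation conjecture, extended to stacks in [To, Conjecture 2.10], was known in cases such as local surfaces and local curves [MT, To, KK].

### New results

**Theorem A.** *Let $X$ be a smooth quasi-projective threefold. Every $\gamma\in{\rm Chow}_\beta(X)$ has a Zariski neighbourhood over which $\det R{\rm Hom}(E,E)$ is trivial on the stack of all compactly supported one-dimensional sheaves of class $\beta$.*

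This proves [To, Conjecture 2.10], and makes the definition of $n_{g,\beta}$ unconditional.

**Theorem B.** *Let $\mathcal X\to B$ be a smooth projective morphism of complex varieties whose fibres are threefolds with trivial canonical bundle. Let $\beta_b\in H_2(X_b,\mathbb Z)$ be a locally constant family of classes over an analytic open subset of $B$. Then $n_{g,\beta_b}(X_b)$ is locally constant in $b$, for every $g$.*

Nothing is assumed about the curves, or about smoothness or flatness of the moduli spaces. In particular, the conjectured equality with the invariants extracted from Gromov–Witten theory now depends only on the deformation class of $(X,\beta)$. We do not prove that equality.

### Method

The difficulty is that the functions $\nu^i$ do not specialize. For instance, the moduli space can be a curve of genus $h$ that deforms to the $2h-2$ zeros of a holomorphic one-form.

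We join the special fibre to the nearby fibre by finitely many steps, one for each order of vanishing of the potential (§4). Each step is a perverse sheaf on the product of the Chow variety with $\mathbb C$. It is defined only locally on the Chow variety, and only up to translations of $\mathbb C$.

To compare the two ends of a step we use the key idea of Maulik and Treumann [MTr]. Compactly supported real constructible functions form a cosheaf. Hence an index formula proved for such functions in charts holds on any object glued from those charts. They glue by finite groups, and we glue by translations (§2).

### Conventions

Sheaves have rational coefficients. We use derived $\infty$-categories, so cones are functorial. We write $\chi(F)$ for the stalkwise Euler characteristic, and $\int$ for integration against $\chi_c$. For a holomorphic function $h$, put
$$\psi_hF=(R\Gamma_{\{{\rm Re}\,h>0\}}F)|_{h=0},\qquad \phi_hF=(R\Gamma_{\{{\rm Re}\,h\le0\}}F)|_{h=0}.$$
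On complex constructible complexes, $\psi_h[-1]$ and $\phi_h$ are perverse t-exact. They commute with proper direct image and smooth pullback [KS, §§8.6, 10.3].

Throughout, $\Delta$ is a small disc with coordinate $t$. For $\psi_t$ we use the ray $t>0$ in place of the half-plane. This gives the same functor on complex constructible complexes.

## 2. An index formula

For a complex space $Y$, let $\mathcal D(Y)$ consist of the complexes on $Y\times\mathbb C$ whose extension by zero to $Y\times\mathbb P^1$ is complex constructible. Let $\tau$ be the coordinate on $\mathbb C$ and $p$ the projection to $Y$. For $K\in\mathcal D(Y)$ define
$$\Pi K={\rm cone}(p^*Rp_*K\to K),$$
$${\rm In}\,K=\bigoplus_{z\in\mathbb C}\phi_{\tau-z}K,\qquad {\rm Out}\,K={\rm fib}(Rp_*K\to\psi_{1/\tau}K).$$
The sum is locally finite on $Y$. The projector $\Pi$ is familiar from exponential Hodge theory [KoS].

**Lemma 2.1.** *These three functors are t-exact and commute with proper direct image in $Y$. Moreover ${\rm In}\,\Pi={\rm In}$ and ${\rm Out}\,\Pi={\rm Out}$.*

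*Proof.* Compatibility with direct image is proper base change. The last assertion holds because In and Out kill pullbacks from $Y$. The functor In is t-exact because $\phi$ is.

Let $K$ be perverse. Since $p$ is smooth and Stein of relative dimension one, $Rp_*K$ lies in perverse degrees $-1$ and $0$ [KS, §10.3]. Put $A={}^p\mathcal H^{-1}Rp_*K$.

The kernel of $p^*A[1]\to K$ is a perverse subobject of a pullback, so its microsupport annihilates $\partial_\tau$. It therefore equals $p^*A'[1]$ for some $A'\subset A$. By adjunction the inclusion $A'\to A$ is zero. So the kernel vanishes, and $\Pi K$ is perverse.

Finally $Rp_*\Pi K=0$, so ${\rm Out}\,K=\psi_{1/\tau}(\Pi K)[-1]$ is perverse. ∎

**Proposition 2.2.** *Let $T$ be a compact complex space with an open cover $(U_\alpha)$. For each $\alpha$, let $(K_{\alpha j})_j$ be a finite family in $\mathcal D(U_\alpha)$. Suppose that near each point of $U_\alpha\cap U_{\alpha'}$ the nonzero members of the two families agree up to order, isomorphism, and a translation of each member in $\tau$.*

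*Then the functions $\sum_j\chi({\rm Out}\,K_{\alpha j})$ glue to a function $\nu_{\rm out}$ on $T$, the functions $\sum_j\chi({\rm In}\,K_{\alpha j})$ glue to a function $\nu_{\rm in}$, and*
$$\int_T\nu_{\rm out}=\int_T\nu_{\rm in}.$$

*Proof.* The functions glue because translations do not change $\chi({\rm In}\,K)$ or $\chi({\rm Out}\,K)$.

Compactify $\mathbb C=\mathbb R^2$ to the semialgebraic square $Q=[-\infty,\infty]^2$. Translations extend to $Q$, and so does $r={\rm Re}\,\tau$. For a real constructible complex $F$ on $U_\alpha\times Q$, define constructible functions
$$\Theta F(q)=\chi\big((R\Gamma_{\{r>r(q)\}}F)_q\big),\qquad DF(x)=\int_{\{x\}\times Q}\Theta F .$$
Locally, $\Theta F$ differs from $\chi(F)$ on only finitely many levels of $r$. The operator $D$ is additive in triangles, local on $U_\alpha$, and invariant under translations.

*Step 1: if $F$ has compact support, then $\int DF=0$.* Put $L=\chi(Rr_*F)$. By proper base change, the integral of $\Theta F$ over the level $r=s$ is the right limit $L(s+0)$ for $s<\infty$. It is $0$ for $s=\infty$. This function of $s$ is a combination of indicator functions of half-open intervals $[s,s')$. Such intervals have $\chi_c=0$.

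*Step 2: if $K\in\mathcal D(U_\alpha)$ is extended by zero, then $DK=\chi({\rm Out}\,K)-\chi({\rm In}\,K)$.* At an interior point $(x,z)$,
$$\Theta K(x,z)=\chi(K)(x,z)-\chi(\phi_{\tau-z}K)(x).$$
Let $N$ be a small closed ball about $x$. By the Milnor–Lê fibration theorem, the direct image of $K|_{N\times\mathbb C}$ to $\mathbb C$ is locally constant for large $|\tau|$, with stalk $(\psi_{1/\tau}K)_x$. Hence $\Theta K=\chi(\psi_{1/\tau}K)(x)$ on the open left edge of $\{x\}\times Q$.

On the right edge, $\Theta K=0$ by definition. It also vanishes on the top and bottom edges. Indeed, for an open interval $J$, a constant sheaf on $J\times[R,\infty)$ extended by zero to $J\times[R,\infty]$ has no cohomology. The open left edge has $\chi_c=-1$, so
$$DK=\chi(Rp_!K)-\chi({\rm In}\,K)-\chi(\psi_{1/\tau}K).$$
The cone of $Rp_!K\to Rp_*K$ is the cohomology of a circle with coefficients in $\psi_{1/\tau}K$, which has Euler characteristic zero. This proves Step 2.

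*Step 3: the cosheaf argument.* Triangulate $T$ subanalytically so that the closure of each open simplex $\sigma$ lies in some $U_{\alpha(\sigma)}$. Put
$$d_\sigma=\sum_jD\big((K_{\alpha(\sigma)j})_{\sigma\times\mathbb C}\big).$$
This function is supported on $\bar\sigma$, and has integral zero by Step 1.

Fix $x\in U_\alpha$. By locality and translation invariance, every $d_\sigma(x)$ can be computed with the single family $(K_{\alpha j})_j$. Additivity and Step 2 give $\sum_\sigma d_\sigma(x)=\nu_{\rm out}(x)-\nu_{\rm in}(x)$. Now integrate over $T$. ∎

## 3. Critical structures and gluing

This section adapts ideas of [Jo, BBDJS, KL] to a wider class of sheaves. Algebraic relative d-critical structures appear in [KKPS].

Let $M$ be a complex space over $\Delta$. A *chart* $(W,f)$ consists of:

- a manifold $W$ submersive over $\Delta$;
- a holomorphic function $f$ on $W$, called the potential;
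- an identification over $\Delta$ of an open subspace of $M$ with the relative critical locus $R\subset W$ of $f$.

The ideal $I$ of $R$ is generated by the derivatives of $f$ along the fibres. The *dimension* of the chart is $\dim W-1$.

Two charts are *compatible* if $f'\circ\theta-f\in I^2$ for local $\Delta$-maps $\theta:W\to W'$ extending the identity of $M$. By Taylor's formula, the choice of $\theta$ does not matter. An *isomorphism* of charts is an invertible such $\theta$ with $f'\circ\theta=f$.

A *critical structure* is an atlas of compatible charts. We may add squares of new variables to any potential, and so arrange that finitely many charts have the same dimension. Critical structures pull back along $t\mapsto t^e$. They induce d-critical structures on the fibres $M_t$, after subtracting the locally constant function $f|_{M_t^{\rm red}}$.

Use fibre coordinates $x$, and write $\nabla f$ and $H$ for the gradient and Hessian in $x$. Near $m\in R$, the splitting lemma with parameters gives
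$$f=f_1(x',t)+y_1^2+\dots+y_r^2,$$
where $f_1$ has zero Hessian at $m$. Thus $O(r)$ acts by automorphisms of the germ of the chart.

**Lemma 3.1.**

*(a) Compatible charts of equal dimension are locally isomorphic.*

*(b) Every automorphism of the germ of a chart at $m$, after composition with an element of $O(r)$, is joined to the identity by a holomorphic family of automorphisms.*

*Proof.* We use Moser's argument. Let $h=\nabla f^Ta\nabla f$ with $a$ a symmetric matrix of functions. Suppose the Hessian $2HaH$ of $h$ vanishes at $m$. Then $\nabla h=A\nabla f$ with $A\equiv2Ha \bmod I$, so $A(m)^2=0$. The vector field
$$\eta_\mu=-(1+\mu A^T)^{-1}a\nabla f,\qquad 0\le\mu\le1,$$
is defined near $m$, has coefficients in $I$, and satisfies $\eta_\mu(f+\mu h)=-h$. Its time-one flow $\Psi$ is the identity on $R$ and satisfies $(f+h)\circ\Psi=f$. The construction is holomorphic in parameters, and gives $\Psi={\rm id}$ when $a=0$.

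(a) Choose $\theta$ extending the identity of $M$. Both Hessians at $m$ have kernel $T_mM_t$. Changing $\theta$ by elements of $I$ changes $d\theta(m)$ by an arbitrary linear map killing this kernel. So we may assume that $d\theta(m)$ is invertible and matches the Hessians. Apply Moser's argument to $h=f'\circ\theta-f$.

(b) Write the automorphism as $\theta(x)=x+b\nabla f$. Its differential at $m$ is the identity on $\ker H$ and is orthogonal on the quotient by $\ker H$. After composing with an element of $O(r)$, it is the identity on the quotient too. Then $\theta_\lambda(x)=x+\lambda b\nabla f$ is invertible at $m$ and preserves $H(m)$ for every $\lambda$.

Taylor's formula gives $f\circ\theta_\lambda-f=\nabla f^Ta_\lambda\nabla f$ with $a_0=0$. The left side vanishes at $\lambda=1$, so replacing $a_\lambda$ by $a_\lambda-\lambda a_1$ we may also assume $a_1=0$. Moser's argument gives $\Psi_\lambda$ for $\lambda$ near $[0,1]$, with $\Psi_0=\Psi_1={\rm id}$. The family $\theta_\lambda\circ\Psi_\lambda$ works. ∎

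An automorphism has $\det d\theta=\pm1$ on $R^{\rm red}$. So the bundles $K_{W/\Delta}^{\otimes2}|_{R^{\rm red}}$ glue to a line bundle $K_{M/\Delta}$ on $M^{\rm red}$. Its restriction to each fibre is Joyce's virtual canonical bundle.

An *orientation* is a square root of $K_{M/\Delta}$. Comparing it with the square root $K_{W/\Delta}$ gives a sign local system $\mathcal L_W$ on $R$. An automorphism $\theta$ acts on $\mathcal L_W$ by $\det d\theta$.

Let $W^\flat$ denote one of $W$, $W_0$ or $W_0\times\mathbb C$. A *natural complex* assigns to every pair $(W,f)$ a complex $O(W,f)$ on $W^\flat$, with the following properties.

1. It is supported over $R$, and is perverse up to a shift depending only on $\dim W$.
2. Each $\Delta$-map $\rho:W'\to W$ gives a morphism $\rho^*O(W,f)\to O(W',f\rho)$. These morphisms are compatible with composition, and are invertible for submersions.
3. If $\rho$ is the quotient by a reflection $\iota$, then $O(W,f)=(\rho_*O(W',f\rho))^\iota$.

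**Proposition 3.2.** *Given an oriented critical structure with charts of equal dimension, the shifted complexes $O(W,f)\otimes\mathcal L_W$ glue to a perverse sheaf on $M^\flat$. Isomorphisms between natural complexes that commute with chart isomorphisms also glue.*

*Proof.* We claim that an automorphism $\theta$ acts on $O(W,f)$ by $\det d\theta$.

A family of automorphisms with contractible base $\Lambda$ gives, by property 2, an automorphism of the pullback of $O(W,f)$ to $R^\flat\times\Lambda$. Pullback along this projection is fully faithful. So all members of the family act in the same way.

By Lemma 3.1(b), it remains to treat the reflection $\iota:y\mapsto-y$ for a potential $f_2+y^2$. On the quotient, $y^2$ is a coordinate, so the potential has no critical points. By properties 1 and 3, the $\iota$-invariant part of $O(W,f)$ is zero. Thus $\iota$ acts by $-1$, which proves the claim.

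Automorphisms therefore act trivially on $O(W,f)\otimes\mathcal L_W$. So the transition maps supplied by Lemma 3.1(a) are independent of choices and satisfy the cocycle condition. Perverse sheaves form a stack, and the result follows. ∎

Over a point, with $O=\bigoplus_z\phi_{f-z}\mathbb Q$, these transition maps are those of [BBDJS, Theorem 6.9] for étale maps of charts. The glued sheaf is then $\varphi$.

## 4. From the special fibre to the nearby fibre

Let $(W,f)$ be a chart of dimension $n$. For $c\in\mathbb C\{t\}$ and an integer $a\ge0$, put
$$K_{c,a}=\psi_t\big(\mathbb Q_{\{f=c(t)+t^a\tau\}}\big)\in\mathcal D(W_0),$$
$$P_{c,a}=\phi_\tau K_{c,a},\qquad \Phi_c=\phi_{f-c}\mathbb Q_W .$$
The complexes $K_{c,a}[n]$, $P_{c,a}[n]$ and $\Phi_c[n+1]$ are perverse.

Replacing $c$ by $c+t^ae(t)$ translates $K_{c,a}$ by $-e(0)$. Hence $P_{c,a}$ depends only on $c \bmod t^{a+1}$, and
$${\rm In}\,K_{c,a}=\bigoplus_{z\in\mathbb C}P_{c+zt^a,a},\qquad P_{c,0}=\phi_{f_0-c(0)}\mathbb Q_{W_0}.\tag{1}$$
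Here $f_t=f|_{W_t}$.

The complexes $P_{c,a}$, $\Phi_c$ and, for $a\ge1$, $\Pi K_{c,a}$ are natural complexes. Properties 2 and 3 follow from smooth base change and compatibility with finite direct image. Only the support of $\Pi K_{c,a}$ needs comment. It vanishes near points of $W_0$ where $f\ne c(0)$. At a noncritical point with $f=c(0)$, take $f-c(t)=x_1$ as a coordinate. Then $K_{c,a}=\mathbb Q_{\{x_1=0\}\times\mathbb C}$, which $\Pi$ kills.

Now let $W=V\times\Delta$, with $V\subset\mathbb C^n$ connected and $\nabla f\not\equiv0$. We allow $V$ to be replaced by any relatively compact open subset, and $\Delta$ to shrink.

**Proposition 4.1.** *After any sufficiently divisible base change $t\mapsto t^e$, there are distinct $c_1,\dots,c_r\in\mathbb C\{t\}$ such that, for $t\ne0$, every critical value of $f_t$ is some $c_i(t)$. For any such list the following hold.*

*(a) For each $a\ge1$, $\Pi K_{c,a}=0$ for all but finitely many $c \bmod t^a$.*

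*(b) $P_{c,a}\cong{\rm Out}\,K_{c,a+1}$ for all $c$ and all $a\ge0$.*

*(c) For $a\gg0$, $P_{c_i,a}\cong\psi_t\Phi_{c_i}$, and $P_{c,a}=0$ if $c$ is congruent to no $c_i$ modulo $t^{a+1}$.*

*(d) For small $t\ne0$, $\Phi_{c_i}|_{W_t}\cong\phi_{f_t-c_i(t)}\mathbb Q_{W_t}$.*

*These isomorphisms commute with isomorphisms of charts.*

The idea of blowing up the target of $(t,f)$ to obtain Milnor fibrations is due to Sabbah [Sa]. We give a direct proof of what we need.

### Preparation

Let $Z\to W\times\mathbb P^{n-1}$ be the normalization of the closure of the graph of $[\nabla f]$. Let $R'$ be the normalization of the union of the components of $R^{\rm red}$ on which $t$ is nonconstant.

Only finitely many components of $Z_0$ and $R'_0$ meet the preimage of a compact subset of $V$. We consider only these. After a base change of order divisible by all their multiplicities, and normalizing again, $t$ vanishes to order one along each of them.

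On $R'$ we have $df\wedge dt=0$. So near a general point of each component of $R'_0$, the function $f$ is a convergent series in $t$. By the identity theorem and compactness, these finitely many series give all critical values for small $t\neq0$. This produces the $c_i$.

At a general point of a component $D$ of $Z_0$, expand $f=\sum_jh_j(y)t^j$ in coordinates $(y,t)$. Since $f$ is not a function of $t$, there is a first index $k_D$ for which $h_j$ is nonconstant. Put $c_D=\sum_{j<k_D}h_jt^j$.

Consider two kinds of coordinate planes $S$ mapping to the $(t,w)$-plane:

- the *ordinary plane* of $(c,a)$, with coordinates $(t,u)$ and $w=c(t)+t^au$;
- the *corner plane* of $(c,a)$, with coordinates $(u,v)$, where $t=uv$ and $w=c(t)+t^au$.

Setting $w=f$ makes these coordinates meromorphic functions on $Z$. Call $S$ *good* if there is no $D$ along which both coordinates vanish.

Every corner plane is good, because ${\rm ord}_Du+{\rm ord}_Dv={\rm ord}_Dt=1$. The ordinary plane is good unless $a<k_D$ and $c\equiv c_D \bmod t^{a+1}$ for some $D$.

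**Lemma 4.2.** *Let $S$ be good and $x\in V$. For every small $\epsilon>0$ there is a neighbourhood $N$ of the origin $o\in S$ such that the sets*
$$\{y:\ |y-x|\le\epsilon,\ f(y,t)=w\}$$
*form a locally trivial fibration over $N\setminus\{t\prod_i(w-c_i(t))=0\}$.*

*Proof.* Let $Z'\subset Z\times S$ be the closure of the graph of the meromorphic map $Z\dashrightarrow S$. It has pure dimension $n+1$. Its fibre $Z'_o$ lies in $Z_0$, and by goodness contains no $D$. Hence $\dim Z'_o\le n-1$.

Take a general line $\ell\subset S$ through $o$, with coordinate $s$. Its preimage $Z'_\ell$ has pure dimension $n$, so it has no component inside $Z'_o$.

Let $\alpha=\sum\xi_jdx_j$ be a local contact form on $V\times\mathbb P^{n-1}=\mathbb PT^*V$. On $Z'_\ell\setminus Z'_o$ it is proportional to $\nabla f\cdot dx=dw-\partial_tf\,dt$. Therefore $\alpha\wedge ds=0$ on $Z'_\ell$.

On the normalization of $Z'_\ell$, at a general point of $\{s=0\}$, we have $s=z^k$ for a local coordinate $z$. Then $\alpha\wedge dz=0$, so $\alpha$ vanishes on $\{z=0\}$. Thus the image $\Lambda$ of $Z'_o$ in $\mathbb PT^*V$ is a closed isotropic analytic set.

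By the microlocal Bertini–Sard theorem [KS, Proposition 8.3.12], the conormal directions of a small sphere about $x$ avoid $\Lambda$. But $\Lambda$ contains every limit of conormal directions of the hypersurfaces $\{f_t=w\}$ as the parameter tends to $o$. By compactness, the smooth hypersurfaces with parameter near $o$ are transverse to the sphere. Ehresmann's theorem for manifolds with boundary finishes the proof. ∎

### Proof of Proposition 4.1

Put $\mathbb S=\{(t,w)\in\Delta\times\mathbb C:t>0\}$. Let $G$ be the constant sheaf on $\{w=f\}\subset V\times\mathbb S$. For $x\in V$, let $G_\epsilon$ be its restriction to $\bar B_\epsilon(x)\times\mathbb S$, extended by zero. Let $L_\epsilon$ be the direct image of $G_\epsilon$ on $\mathbb S$.

Let $F$ be a functor from complexes on $V\times\mathbb S$ to complexes on $V$, built from cones and from direct and inverse images in the second factor. Then
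$$H^k(FG)_x=\varinjlim_\epsilon H^k(FL_\epsilon).\tag{2}$$
Indeed, $FL_\epsilon=R\Gamma(V,FG_\epsilon)$ by proper base change. The complex $FG_\epsilon$ is supported on the closed ball and agrees with $FG$ on the open ball. So this direct system is interleaved with the system $R\Gamma(B_\epsilon(x),FG)$.

It therefore suffices to check that a natural map between such functors is invertible on $L_\epsilon$. All the maps below are restriction or base change maps, so they commute with chart isomorphisms.

**(a)** Suppose the ordinary plane of $(c,a-1)$ is good, and $c\not\equiv c_i \bmod t^a$ for all $i$. This excludes only finitely many classes modulo $t^a$. By Lemma 4.2, $L_\epsilon$ is constant on the part of $\mathbb S$ near the origin of that plane. Its nearby cycles in the coordinate $\tau=u/t$ are then constant on $\mathbb C$. By (2), $\Pi K_{c,a}=0$.

**(b)** Write $K=K_{c,a}$, with coordinate $u$, and $K^+=K_{c,a+1}$, with coordinate $\tau=u/t$. Blow up the origin of the ordinary plane of $(c,a)$. The fibre over $t=0$ becomes $\mathbb C_u\cup\mathbb P^1_\tau$. Its node $o$ is the origin of the corner plane, where $v=1/\tau$.

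Let $\tilde G$ be the direct image of $G$ on the product of $V$ with the blow-up. It restricts to $K$ over $\mathbb C_u\setminus0$ and to $K^+$ over $\mathbb C_\tau$. By proper base change, $K|_{u=0}$ is the direct image of $\tilde G|_{V\times\mathbb P^1}$ on $V$.

On $\mathbb S$, the conditions ${\rm Re}\,u>0$ and ${\rm Re}\,v>0$ define the same open set. Restrict $G$ to this set, take the direct image on the blow-up, and restrict to $V\times\{o\}$. Call the result $J$. Restriction maps give a commutative diagram
$$\begin{array}{ccccc}
K|_{u=0}&=&K|_{u=0}&\longrightarrow&Rp_*K^+\\
\downarrow&&\downarrow&&\downarrow\\
\psi_uK&\longleftarrow&J&\longrightarrow&\psi_{1/\tau}K^+ .
\end{array}$$
The fibres of the outer columns are $P_{c,a}$ and ${\rm Out}\,K^+$. We show that the horizontal maps are invertible.

No curve $\{w=c_i(t),\ t\ne0\}$ approaches $o$. On such a curve $u$ is a Laurent series in $t$, so $u$ and $t/u$ cannot both tend to zero. By Lemma 4.2, $L_\epsilon$ is therefore locally constant on the part of $\mathbb S$ near $o$. That region is $(0,\delta)^2\times S^1$, with coordinates $(|u|,|v|,\arg u)$.

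Evaluate the diagram on $L_\epsilon$. The three bottom terms all become the sections of $L_\epsilon$ over $(0,\delta)^2\times(-\frac\pi2,\frac\pi2)$. The cone of the top right map is the cone of the map from $\tilde G_o$ to the cohomology of $K^+$ on a small punctured disc about $\tau=\infty$. This map identifies both with $R\Gamma(S^1,L_\epsilon)$. This proves (b).

**(d)** Choose a Whitney stratification of $\{f=c_i\}$ satisfying Thom's condition for $f-c_i$. For small $t\ne0$, the function $t$ is a submersion on every stratum. So $W_t$ and the real hypersurface $\{t>0\}$ are noncharacteristic for $R\Gamma_{\{{\rm Re}(f-c_i)\le0\}}\mathbb Q_W$ along $\{f=c_i\}$. Restriction to either therefore commutes with this local cohomology [KS, Proposition 5.4.13]. This gives (d). With $u=(w-c_i)/t^a$, it also gives
$$\Phi_{c_i}|_{t>0}=(R\Gamma_{\{{\rm Re}\,u\le0\}}G)|_{u=0}.\tag{3}$$

**(c)** Take $a\ge\max k_D$ so large that the $c_i$ are distinct modulo $t^{a+1}$. Then the ordinary plane of $(c,a)$ is good for every $c$. The vanishing statement follows from (b) and the proof of (a).

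Let $j$ be the inclusion of $\mathbb S$ in the ordinary plane of $(c_i,a)$. Using (3), there are natural maps
$$P_{c_i,a}\longleftarrow\big(R\Gamma_{\{{\rm Re}\,u\le0\}}Rj_*G\big)\big|_{t=u=0}\longrightarrow\psi_t\Phi_{c_i}.$$
Near the origin, $L_\epsilon$ is locally constant off $\{u=0\}$, by Lemma 4.2. It is also locally constant on a short segment $\{u=0,\ 0<t<\delta\}$, since it is subanalytically constructible up to $t=0$. So near the origin it is pulled back from the $u$-disc [KS, Proposition 2.7.8]. For such a complex both maps are invertible. Now apply (2). ∎

## 5. An invariance theorem

**Theorem C.** *Let $M$ be a complex space over $\Delta$. Let $\pi:M^{\rm red}\to T$ be a proper map over $\Delta$, with $T\to\Delta$ proper. Suppose $T$ has an open cover $(U_\alpha)$ such that:*

- *each open subspace $\pi^{-1}(U_\alpha)$ of $M$ has an oriented critical structure;*
- *over a neighbourhood of each point of $U_\alpha\cap U_{\alpha'}$, the two structures differ by adding one function of $t$ to all potentials, and the orientations are isomorphic.*

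*Fix $i$. Let $\varphi_t$ be the resulting vanishing cycle sheaves on $M_t$, defined locally over $T_t$. Put $\nu_t=\chi({}^p\mathcal H^iR\pi_*\varphi_t)$, a function on $T_t$. Then $\int_{T_t}\nu_t$ is constant for $t$ near $0$.*

*Proof.* By properness we may shrink $\Delta$ and the $U_\alpha$ so that only finitely many relatively compact charts are involved. Add at least one square to each potential, so that all charts have the same dimension $n$. Make one base change for which Proposition 4.1 holds in every chart, and use one list $c_1,\dots,c_r$ for all of them.

Over each $U_\alpha$, Proposition 3.2 glues $\Pi K_{c,a}[n]$ (for $a\ge1$), $P_{c,a}[n]$ and $\bigoplus_j\Phi_{c_j}[n+1]$. Call the resulting perverse sheaves $\mathbf K_{c,a}$, $\mathbf P_{c,a}$ and $\mathbf\Phi$. Put
$$\mu_a=\sum_{c\bmod t^{a+1}}\chi\big({}^p\mathcal H^iR\pi_*\mathbf P_{c,a}\big).$$
The sum is finite by Proposition 4.1(a,b). Adding a function of $t$ to the potentials permutes its terms. So $\mu_a$ is a well-defined function on $T_0$. By (1), $\mu_0=\nu_0$.

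For $a\ge1$, consider on each $(U_\alpha\cap T_0)\times\mathbb C$ the family
$${}^p\mathcal H^iR(\pi\times{\rm id})_*\mathbf K_{c,a},\qquad c\in\mathbb C[t],\ \deg c<a .$$
It has finitely many nonzero members. On overlaps the families agree locally up to permutation and translation. By Lemma 2.1, In and Out commute with $R\pi_*$ and with ${}^p\mathcal H^i$. So Proposition 4.1(b) gives $\nu_{\rm out}=\mu_{a-1}$, and (1) gives $\nu_{\rm in}=\mu_a$. By Proposition 2.2,
$$\int_{T_0}\mu_{a-1}=\int_{T_0}\mu_a\qquad\text{for all }a\ge1 .$$

Finally, put $F={}^p\mathcal H^iR\pi_*\mathbf\Phi$ on $U_\alpha$. For small $t\ne0$, Proposition 4.1(d) gives $\mathbf\Phi|_{M_t}[-1]=\varphi_t$. Also $T_t$ is transverse to a stratification adapted to $R\pi_*\mathbf\Phi$, so shifted restriction to $T_t$ commutes with perverse cohomology. Hence $\nu_t=-\chi(F)|_{T_t}$.

The functions $\nu_t$ for $t\neq0$, extended by zero, thus form a constructible function on $T$. Its specialization to $T_0$ is locally $\chi(\psi_tF[-1])$. By Proposition 4.1(c), this equals $\mu_a$ for $a\gg0$. Specialization commutes with proper direct image, so
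$$\int_{T_t}\nu_t=\int_{T_0}\mu_a=\int_{T_0}\mu_0=\int_{T_0}\nu_0 .\qquad∎$$

## 6. Moduli of one-dimensional sheaves

### 6.1 Proof of Theorem A

We prove a relative version. The use of the moving lemma recalls Bloch's construction of biextensions [Bl].

**Proposition 6.1.** *Let $\mathcal X\to B$ be a smooth morphism of relative dimension three between smooth quasi-projective varieties. Let $E$ be a flat family of properly supported one-dimensional sheaves on its fibres, parametrized by a scheme or algebraic stack $S$ over $B$. Let $C$ be a compact curve in one fibre.*

*There is a closed subset $N\subset\mathcal X\times_B\mathcal X$, disjoint from $C\times C$, such that $\det R{\rm Hom}(E,E)$ is trivial on the open part of $S$ where ${\rm Supp}(E_s)\times{\rm Supp}(E_s)$ misses $N$.*

*Proof.* Put $Y=\mathcal X\times_B\mathcal X$, and filter $K_0(Y)$ by codimension of support. The cycle map $CH^k(Y)\to{\rm gr}^kK_0(Y)$ is surjective [Fu, Example 15.1.5]. By Chow's moving lemma [Fu, §11.4], a cycle of codimension $k\ge3$ is rationally equivalent to one disjoint from the surface $C\times C$.

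The diagonal has codimension three. Induction along the filtration therefore gives
$$[\mathcal O_{\rm diag}]=\sum_jm_j[\mathcal O_{N_j}]\quad\text{in }K_0(Y),$$
where the $N_j$ are subvarieties disjoint from $C\times C$. Put $N=\bigcup N_j$.

The complex $E^\vee\boxtimes E$ on $Y\times_BS$ is perfect, with support proper over $S$. So
$$G\longmapsto\det R{\rm pr}_{S*}\big((E^\vee\boxtimes E)\otimes^L G\big)$$
defines a homomorphism $K_0(Y)\to{\rm Pic}(S)$. It sends $\mathcal O_{\rm diag}$ to $\det R{\rm Hom}(E,E)$. Over the stated open set, the complex attached to each $\mathcal O_{N_j}$ is zero. ∎

Take $C$ to be the support $|\gamma|$. The condition $(|\gamma'|\times|\gamma'|)\cap N=\emptyset$ defines a Zariski neighbourhood of $\gamma$ in the Chow variety. Theorem A follows. ∎

### 6.2 Proof of Theorem B

Resolve $B$, and join nearby points by pieces of algebraic curves. This reduces us to proving constancy near a point $0$ of a smooth affine curve $B$. After shrinking $B$, choose a relative volume form $\Omega$ and a disc $\Delta$ about $0$.

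Let $M\to B$ be the projective relative moduli scheme of stable sheaves with $\chi=1$ and the given degree. It has a universal sheaf $E$. Over $\Delta$ we keep only the open and closed part of class $\beta$.

Chow forms [KM] define a morphism from $M^{\rm red}$ to a projective space over $B$. Let $\pi:M^{\rm red}\to T$ be its Stein factorization, so that $\pi$ has connected fibres. Finite direct images are t-exact and preserve Euler integrals. We may therefore compute $n_{g,\beta}(X_t)$ using $T_t$.

We now verify the hypotheses of Theorem C.

**Step 1. The symplectic form as a classical de Rham class.** Embed $M$ in $P=\mathbb P^d\times B$, with $d\ge1$ and ideal $I$. Let $C^\bullet$ be the $I$-adic completion of $\Omega^\bullet_{P/B}$. Filter it by $F^kC^j=I^{k-j}C^j$, where $I^l=\mathcal O$ for $l\le0$.

There is a natural filtered multiplicative map
$$\widehat{DR}(M/B)\to C^\bullet\tag{4}$$
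from the Hodge-completed derived de Rham complex; compare [Bh]. It exists because the source is initial among complete filtered commutative algebras over the base equipped with a map from $\mathcal O_M$ to ${\rm gr}^0$ [Ra]. It is functorial in the embedding and in the base. On ${\rm gr}^1$ it is the usual map $\mathbb L_{M/B}\to[I/I^2\to\Omega^1_{P/B}|_M]$.

The derived moduli stack of sheaves has a relative $(-1)$-shifted symplectic form, compatible with base change [PTVV, Theorems 2.5 and 2.12]. Pull it back along the map classifying $E$ and apply (4). This gives a class
$$\omega\in H^1(M,F^2C^\bullet).$$

We recall the construction in [PTVV]. The universal closed $2$-form on the stack of perfect complexes gives a class $\kappa$ of degree four in the *absolute* de Rham cohomology of $\mathcal X\times_BM$. One projects $\kappa$ to de Rham cohomology relative to $\mathcal X$. One then applies the trace $R\Gamma(\mathcal X,\mathcal O)\to\mathcal O_B[-3]$ defined by $\Omega$.

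From now on we work analytically over $\Delta$. Put $\bar C^\bullet=C^\bullet/F^{d+2}$. Let $\mathcal A\subset C^0$ be the sheaf-theoretic inverse image of $\mathcal O_\Delta$ on $M$.

**Step 2. Exactness locally over $T$.** We claim that the image of $\omega$ in $H^1(M,\bar C^\bullet)$ comes from a class $\xi\in H^1(M,\mathcal A)$ that vanishes near each fibre of $\pi$ over $T_0$.

The completed absolute holomorphic de Rham complex resolves the constant sheaf $\mathbb C$ [Ha, Chapter IV]. So $\kappa$ gives a topological class. Trivialize $\mathcal X$ topologically over $\Delta$, so that $\kappa\in H^4(X_0\times M,\mathbb C)$. Write its $(3,1)$ Künneth component as $\sum_je_j\otimes\kappa_j$, where $(e_j)$ is a basis of $H^3(X_0,\mathbb C)$.

The map from $\mathbb C$ to the de Rham complex relative to $\mathcal X$ factors through the inverse image sheaf of $\mathcal O_{\mathcal X}$. By proper base change, the trace carries the cohomology of that sheaf to the cohomology of $\mathcal A$. So the image of $\omega$ comes from
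$$\xi=\sum_j\Big(\int_{X_t}e_j\wedge\Omega_t\Big)\kappa_j\in H^1(M,\mathcal A),$$
up to a fixed normalizing constant.

Let $\Sigma$ be a fibre of $\pi$ over $T_0$, with cycle $\gamma$. Off the support of $E$, the classifying map to perfect complexes is constant, so $\kappa$ vanishes there. In particular it vanishes on $(X_0\setminus|\gamma|)\times\Sigma$.

The restriction $H^3(X_0)\to H^3(X_0\setminus|\gamma|)$ is injective, because
$$H^3(X_0,X_0\setminus|\gamma|)=H_3(|\gamma|)=0.$$
Hence every $\kappa_j$ vanishes on $\Sigma$. As $\pi$ is proper, each $\kappa_j$ vanishes on the preimage of a neighbourhood of $\pi(\Sigma)$. This proves the claim.

In Čech terms, there is a fine open cover $(M_i)$ of $M$, with holomorphic functions $f_i$ on $P$ near $M_i$, such that:

- the relative differential $df_i$ lies in $I\Omega^1$ and locally represents $\omega$ in $F^2\bar C^\bullet$;
- $f_i-f_j\equiv\xi_{ij} \bmod I^2$, where $(\xi_{ij})$ is a cocycle in $\mathcal A$ representing $\pm\xi$.

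**Step 3. The $f_i$ give charts.** Fix $m\in M_i$. Choose a submanifold $W\subset P$, submersive over $\Delta$, that contains $M$ near $m$ and has relative dimension $\dim T_mM_t$. Write $I$ also for the ideal of $M$ in $W$.

Let $\mathbb E=(R{\rm Hom}(E,E)[1])^\vee$ be the pullback of the relative cotangent complex of the derived moduli stack. The map $\mathbb E\to\mathbb L_{M/B}$ is an isomorphism on $H^0$ and is surjective on $H^{-1}$.

The sheaves are simple. Hence $\mathbb E$ is locally the direct sum of $\mathcal O[-1]$, its Serre dual $\mathcal O[2]$, and
$$\mathbb E'=\tau^{[-1,0]}\mathbb E=[E^{-1}\to E^0].$$
Choose this free presentation to be minimal at $m$. The map to $[I/I^2\to\Omega^1_{W/\Delta}|_M]$ then identifies $E^0$ with $\Omega^1_{W/\Delta}|_M$, and gives a surjection $E^{-1}\to I/I^2$.

The underlying $2$-form has a component in $E^{-1}\otimes E^0$. By nondegeneracy and minimality, it identifies $E^{-1}$ with $T_{W/\Delta}|_M$ near $m$. Its image $\zeta\in I\Omega^1/I^2\Omega^1$ represents $\omega$ in ${\rm gr}^2_F$. Under these identifications, the surjection $E^{-1}\to I/I^2$ is contraction with $\zeta$.

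Both $df_i|_W$ and $\zeta$ represent $\omega$ in ${\rm gr}^2_F$. So there is $f\equiv f_i|_W \bmod I^2$ with $df\equiv\zeta \bmod I^2\Omega^1$. The fibre derivatives of $f$ generate $I/I^2$, and hence generate $I$ by Nakayama's lemma. Thus $(W,f)$ is a chart. We also obtain an isomorphism
$$\mathbb E'\cong\big[T_{W/\Delta}\xrightarrow{\ {\rm Hess}\,f\ }\Omega^1_{W/\Delta}\big]\big|_M\tag{5}$$
that respects the map to $\Omega^1_{M/\Delta}$ and the duality pairing.

Since $df_i\in I\Omega^1$, Taylor's formula shows that all charts obtained from one $f_i$ are compatible. Charts obtained from $f_i$ and $f_j$ are compatible up to adding $\xi_{ij}$.

By Step 2, after shrinking $\Delta$ we can cover $T$ by open sets $U_\alpha$ over which $\xi$ is a coboundary. Correcting the $f_i$ by functions of $t$ gives a critical structure on each $\pi^{-1}(U_\alpha)$. On overlaps these structures differ by a section of $\mathcal A$. The fibres of $\pi$ are compact and connected, so near each fibre this section is a single function of $t$.

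**Step 4. The fibres have the canonical d-critical structure.** By [BBBJ, Theorems 2.10 and 3.18], the canonical structure on $M_t$ is described by minimal Darboux charts. Such a chart has:

- coordinates $x_j$ on a smooth variety of dimension at most $d$;
- a function $h$ whose critical locus, with ideal $J$, is étale over $M_t$;
- generators $y_j$ of degree $-1$, with differential $\partial h/\partial x_j$.

The symplectic form pulls back to $\sum dy_j\,dx_j$, and the d-critical structure is $h \bmod J^2$.

In this model (4) sends $y_j$ to $0$ and $dy_j$ to $-\partial h/\partial x_j$. So it sends the symplectic form to $dh$, up to a universal sign that we absorb into $\omega$.

Extend the map ${\rm Crit}(h)\to M_t$ locally to a map $\rho$ into $\mathbb P^d$. By naturality of (4),
$$d(f_i\circ\rho-h)\in d(J^2)+J^{d+1}\Omega^1 .$$
Subtract from $f_i\circ\rho-h$ an element of $J^2$ and a constant. We obtain a germ $e$ that vanishes at the given point and has all its derivatives in $J^{d+1}$.

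A germ vanishing at a point is integral over the ideal of its derivatives, as one sees by restricting to arcs. In a regular local ring of dimension at most $d$, the Briançon–Skoda theorem [HS, Chapter 13] gives $\overline{J^{d+1}}\subset J^2$. Therefore $e\in J^2$, and our structure restricts to the canonical one.

**Step 5. Orientations.** Taking determinants in (5) gives local isomorphisms
$$\det\mathbb E=\det\mathbb E'\cong K_{W/\Delta}^{\otimes2}|_M.$$
Adding squares to $f$ adds an acyclic summand to (5), so we may assume that the charts have equal dimension.

Compare two identifications (5) through a chart isomorphism. At each point, the resulting automorphism of $\mathbb E'$ is the identity on $H^0$, the cotangent space of $M_t$. It preserves the pairing, so it is also the identity on $H^{-1}$. Its determinant is therefore $1$. Hence
$$K_{M/\Delta}\cong\det R{\rm Hom}(E,E)|_{M^{\rm red}}.$$

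By Proposition 6.1, we may shrink the $U_\alpha$ so that this bundle is trivial on each $\pi^{-1}(U_\alpha)$. Each trivialization defines an orientation.

Two trivializations differ by a holomorphic unit. This unit is constant on each fibre of $\pi$, so it has a square root near that fibre. The orientations are therefore isomorphic locally over $T$. For the same reason, on each $M_t$ they agree locally over $T_t$ with the orientations used to define $n_{g,\beta}(X_t)$.

All hypotheses of Theorem C now hold. Its integrals are the coefficients of
$$\sum_gn_{g,\beta}(X_t)(y^{1/2}+y^{-1/2})^{2g}.$$
Only finitely many perverse degrees occur, so this polynomial is constant near $t=0$. Theorem B follows. ∎

## References

- [Be] K. Behrend, *Donaldson–Thomas type invariants via microlocal geometry*, Ann. of Math. 170 (2009).
- [BBBJ] O. Ben-Bassat, C. Brav, V. Bussi, D. Joyce, *A 'Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications*, Geom. Topol. 19 (2015).
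- [BBDJS] C. Brav, V. Bussi, D. Dupont, D. Joyce, B. Szendrői, *Symmetries and stabilization for sheaves of vanishing cycles*, J. Singul. 11 (2015).
- [Bh] B. Bhatt, *Completions and derived de Rham cohomology*, arXiv:1207.6193.
- [Bl] S. Bloch, *Cycles and biextensions*, Contemp. Math. 83 (1989).
- [dCM] M. de Cataldo, D. Maulik, *The perverse filtration for the Hitchin fibration is locally constant*, arXiv:1808.02235.
- [Fu] W. Fulton, *Intersection Theory*, Springer.
- [Ha] R. Hartshorne, *On the de Rham cohomology of algebraic varieties*, Publ. Math. IHÉS 45 (1975).
- [HS] C. Huneke, I. Swanson, *Integral Closure of Ideals, Rings, and Modules*, Cambridge, 2006.
- [Jo] D. Joyce, *A classical model for derived critical loci*, J. Differential Geom. 101 (2015).
- [Ka] S. Katz, *Genus zero Gopakumar–Vafa invariants of contractible curves*, J. Differential Geom. 79 (2008).
- [KK] T. Kinjo, N. Koseki, *Cohomological χ-independence for Higgs bundles and Gopakumar–Vafa invariants*, arXiv:2112.10053.
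- [KKPS] A. Khan, T. Kinjo, H. Park, P. Safronov, *Perverse pullbacks*, arXiv:2510.16563.
- [KL] Y.-H. Kiem, J. Li, *Categorification of Donaldson–Thomas invariants via perverse sheaves*, arXiv:1212.6444.
- [KM] F. Knudsen, D. Mumford, *The projectivity of the moduli space of stable curves I*, Math. Scand. 39 (1976).
- [KoS] M. Kontsevich, Y. Soibelman, *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson–Thomas invariants*, Commun. Number Theory Phys. 5 (2011).
- [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- [MT] D. Maulik, Y. Toda, *Gopakumar–Vafa invariants via vanishing cycles*, Invent. Math. 213 (2018); arXiv:1610.07303.
- [MTr] D. Maulik, D. Treumann, *Constructible functions and Lagrangian cycles on orbifolds*, arXiv preprint, 2011.
- [PTVV] T. Pantev, B. Toën, M. Vaquié, G. Vezzosi, *Shifted symplectic structures*, Publ. Math. IHÉS 117 (2013).
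- [Ra] A. Raksit, *Hochschild homology and the derived de Rham complex revisited*, arXiv:2007.02576.
- [Sa] C. Sabbah, *Morphismes analytiques stratifiés sans éclatement et cycles évanescents*, Astérisque 101–102 (1983).
- [To] Y. Toda, *Gopakumar–Vafa invariants and wall-crossing*, arXiv:1710.01843.
- [Zh] L. Zhao, *Gopakumar–Vafa invariants and Macdonald formula II*, arXiv:2609.17244.
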